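\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Rat}{\mathrm{Rat}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\im}{\operatorname{Im}}

\title{Density of Hyperbolicity for Real Rational Maps via Local Straightening}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every real rational map of degree $d\geq 2$ can be approximated by real rational maps of the same degree that are hyperbolic on the real circle. Nothing is assumed about the non-real critical points. Consequently, the real entropy is locally constant on an open dense subset of the real moduli space. The proof rests on a straightening theorem that needs neither a polynomial-like restriction nor an attracting cycle. Near a real rational map of degree $d$ satisfying mild conditions, every analytic circle map is quasi-symmetrically conjugate to a nearby real rational map of degree $d$, with Lipschitz bounds.
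\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A rational map $f$ with real coefficients acts on the circle $\hat\R=\R\cup\{\infty\}$. Filom \cite{Fil18} studied the topological entropy $h_\R(f)$ of this action as a function on $\mathcal M'_d-\mathcal S'$, the moduli space of real rational maps of degree $d$ without automorphisms. He showed that $h_\R$ is constant along real families of quasi-conformally conjugate maps. This describes $h_\R$ near a real map whose complex dynamics is stable. However, the density of stability in $\Rat_d(\C)$ \cite{MSS} says nothing about the nowhere dense subset $\Rat_d(\R)$. The goal of this article is to determine the circle dynamics of a typical real rational map in every degree.

A circle map is \textit{hyperbolic} (or Axiom A) if it is uniformly expanding on the complement of the basins of its attracting cycles. This is an open condition.

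\begin{theorem}\label{density}
For every $d\geq 2$, the maps whose restrictions to $\hat\R$ are hyperbolic form an open dense subset of $\Rat_d(\R)$.
\end{theorem}

This is the real Fatou conjecture for rational maps. When all critical points are real, the approximating maps are hyperbolic on the Riemann sphere as well. In general we neither assume nor claim anything about the orbits of the non-real critical points.

It follows that the real entropy is a devil's staircase. Let $\mathcal M'_{d,s}$ be the part of the moduli space where the circle map has topological degree $s$.

\begin{corollary}\label{entropy}
The function $h_\R$ is locally constant on an open dense subset of $\mathcal M'_d-\mathcal S'$, on which its values are logarithms of algebraic numbers. If $\log\max(|s|,1)<t<\log d$ and ${\rm e}^t$ is transcendental, then the isentrope $\{h_\R=t\}$ in the component $\mathcal M'_{d,s}-\mathcal S'$ is nowhere dense and has topological dimension exactly $2d-3$.
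\end{corollary}

Hyperbolic maps are known to be dense among all analytic circle maps \cite{KSS2}, so the problem is to stay in degree $d$. We solve it by showing that $\Rat_d(\R)$ already contains every nearby analytic dynamical system. Call a non-constant analytic circle map \textit{admissible} if its critical points on the circle are simple, it has a periodic point on the circle, and no such periodic point has multiplier $\pm1$.

\begin{theorem}\label{straightening}
Let $f\in\Rat_d(\R)$, $d\geq2$, be admissible and not a flexible Latt\`es map. Let $U\subset\hat\C$ be a neighborhood of $\hat\R$. There are $\delta_0,C>0$ with the following property. Suppose that $g:U\to\hat\C$ is holomorphic, that $g(\hat\R)\subseteq\hat\R$, and that $\delta:=\sup_U{\rm dist}(f,g)<\delta_0$. Then there are a map $R\in\Rat_d(\R)$ with ${\rm dist}(R,f)\leq C\delta$ and a $(1+C\delta)$-quasi-conformal homeomorphism $\Phi$ of $\hat\C$ preserving $\hat\R$ such that
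$$\Phi\circ g=R\circ\Phi\quad\text{on }\hat\R.$$
\end{theorem}

The map $g$ need not be admissible, and the Julia set of $f$ may be the whole sphere. In particular, every entropy value obtained by a small analytic perturbation of $f$ is attained near $f$ in degree $d$. The proof of Theorem \ref{straightening} uses neither complex bounds nor quasi-symmetric rigidity.

\textbf{Motivation.}
The study of $h_\R$ in \cite{Fil18} was meant as a first step towards understanding its level sets. For $d=2$ they are connected in some regions of the moduli space \cite{Fil19,Gao20} and disconnected in another \cite{FP}. We do not address connectedness. Our concern is the more basic question of whether the plateaus of $h_\R$ are dense.

For quadratic polynomials this is the theorem of Graczyk--\'Swi\k{a}tek \cite{GS} and Lyubich \cite{Lyu}. Kozlovski, Shen and van Strien proved density of hyperbolicity for real polynomials of any degree and for smooth and analytic maps \cite{KSS1,KSS2}. A small perturbation of a polynomial is polynomial-like, so it can be brought back to the original degree by the straightening theorem of Douady and Hubbard \cite{DH85}. That surgery hides the dilatation in an attracting basin, which a rational map need not have. Rempe-Gillen and van Strien \cite{RvS} treated families of entire functions, trigonometric polynomials and Blaschke products whose free singular values lie on the invariant line or circle. For entire functions they point out that this restriction should be unnecessary, but that their method requires it. Gao \cite{Gao19} treated real Newton maps whose free critical points are real.

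The work closest to Theorem \ref{straightening} is that of Clark and van Strien \cite{CvS}, which extends \cite{ALM}. Using rigidity and complex bounds, they show that conjugacy classes of analytic interval maps with hyperbolic cycles are manifolds of finite codimension, and they announce applications to density of hyperbolicity in analytic families. Any such application requires the family to be non-degenerate, since a family could lie in a single conjugacy class. For $\Rat_d(\R)$ we prove a strong form of non-degeneracy in Proposition \ref{transversal}.

Several ideas below come from elsewhere. The linearized equation \eqref{linear} is the one used in \cite{ALM}, and its solutions are integrated to conjugacies of piecewise expanding maps in \cite{BS}. The use of quadratic differentials in \S\ref{transversal subsection} follows Thurston's rigidity argument \cite{DH93,Eps}. Condition \eqref{schwarzian} is modeled on the changes of coordinates in \cite{GSS}. The main new ingredient is the estimate of Proposition \ref{gain}, which holds uniformly across all bifurcations near $f$.

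\textbf{Outline.}
In \S\ref{expansion section} we show that maps near $f$ expand the hyperbolic metric on both sides of the circle, and we bound the number of times an orbit visits a given height before leaving an annulus. In \S\ref{straightening section} this bound is used to solve the linearized problem by duality, and Theorem \ref{straightening} follows by integration. Theorem \ref{density} and Corollary \ref{entropy} are proved in \S\ref{density section}. Appendix \ref{appendix} establishes an inequality for the Schwarzian derivative.

\textbf{Notation and Terminology.}
We move $\hat\R$ to the unit circle by the Cayley transform and write $z={\rm e}^{2\pi{\rm i}\zeta}$ with $\zeta=x+{\rm i}y\in\C/\Z$. The circle becomes $\T=\R/\Z$. Derivatives, including the Schwarzian derivative $S$, are taken in the coordinate $\zeta$. We set $Sf=-\infty$ at critical points.

Let $A_r=\{|y|<r\}$. Let $H_r$ be the real Banach space of bounded holomorphic functions on $A_r$ that are real on $\T$, with the supremum norm $|\cdot|_r$. The perturbations of a circle map $f$ are the maps $f+w$ with $w\in H_r$. The space $\bigcup_{r>0}H_r$ carries its usual locally convex inductive limit topology, the $C^\omega$ topology. The real trigonometric polynomials of degree at most $n$ form the space $\mathcal P_n$. Area is denoted by $dA$, and $g^*\mu=(\mu\circ g)\overline{g'}/g'$ is the pullback of a Beltrami coefficient.

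We use three theorems on non-constant analytic circle maps $f$.
\begin{enumerate}
\item[(A)] \cite[Theorem A]{Man}. Suppose $f$ has a periodic point. If a compact forward-invariant set contains no critical point and all its periodic points have multipliers of modulus greater than $1$, then $f$ is uniformly expanding on it. Hence $f$ is hyperbolic if and only if it has a periodic point, no multiplier equals $\pm1$, and every critical point lies in the basin of an attracting cycle.
\item[(B)] \cite[Theorem C(3)]{SV}, which holds for interval maps and for non-invertible circle maps. Every critical point outside the basins of periodic attractors has a neighborhood $V$ such that $S(f^{n+1})(x)<0$ whenever $n\geq 0$ and $f^n(x)\in V$.
\item[(C)] \cite[Theorem 2]{KSS2}. Hyperbolic maps are dense among analytic circle maps in the $C^\omega$ topology.
\end{enumerate}
Theorem (C) is used only in \S\ref{density section}.

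\section{Expansion near the real circle}\label{expansion section}

\subsection{Tame maps}
Admissibility is not an open condition, so we replace it by one that is.

\begin{definition}
A non-constant analytic circle map $f$ is \textit{tame} if its critical points on $\T$ are simple and there is a real trigonometric polynomial $u$ such that
\begin{equation}\label{schwarzian}
Sf+(u\circ f)(f')^2-u<0
\end{equation}
at every point of $\T$ outside the basins of the attracting cycles.
\end{definition}

The set where \eqref{schwarzian} fails is then a compact subset of the basins. Fix a compact neighborhood $Y$ of it inside the basins. For $g$ near $f$ in $f+H_r$, the set $Y$ still lies in the basins, and \eqref{schwarzian} holds for $g$ outside $Y$ with a uniform margin. So tameness is an open condition in each $f+H_r$.

\begin{proposition}\label{tame}
Every admissible map is tame.
\end{proposition}

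The proof is in Appendix \ref{appendix}. Until the end of \S\ref{straightening section}, $f$ is a tame map that extends holomorphically to a neighborhood of $\overline{A_r}$, with values in $\C/\Z$.

\begin{lemma}\label{expansion}
There are $\varepsilon,c>0$ and $0<r_0<\min(r,\frac12)$ such that every $g\in f+H_r$ with $|g-f|_r<\varepsilon$ has the following properties. It maps $A_{r_0}$ into $A_{1/2}$, its critical points in $A_{r_0}$ are real and simple, and $|g'(\zeta)|\geq c|y|$ on $A_{r_0}$. Moreover, every orbit segment $\zeta_0,\dots,\zeta_n$ of $g$ in $A_{r_0}-\T$ satisfies
\begin{equation}\label{hyperbolic derivative}
|(g^n)'(\zeta_0)|\,\frac{|y_0|}{|y_n|}\geq\frac12\exp\Big(c\sum_{k<n}y_k^2\Big),\qquad y_k:=\im\zeta_k .
\end{equation}
\end{lemma}

\begin{proof}
Only \eqref{hyperbolic derivative} needs an argument. When $\zeta$ and $g(\zeta)$ are not real, put
$$L_g(\zeta)=\log\frac{|g'(\zeta)|\,|y|}{|\im g(\zeta)|},\qquad W(\zeta)=\frac13u(x)y^2,\qquad G=L_g-W\circ g+W.$$
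All estimates below are uniform in $g$. Note that $W\circ g-W=O(y^2)$.

Near a critical point $a$ of $g$, write $g=g(a)\pm h^2$ with $h$ real and univalent on a disk of fixed size. Then $L_h=O(y^2)$ and
$$L_g=L_h+\frac12\log\Big(1+\frac{(\im h)^2}{(\operatorname{Re}h)^2}\Big)\geq L_h+\frac{(\im h)^2}{2|h|^2}\geq\Big(\frac{1}{C|\zeta-a|^2}-C\Big)y^2.$$
Thus $G\geq y^2$ on small fixed disks around the critical points of $f$. Outside these disks, Taylor expansion in $y$ gives $L_g=-\frac13Sg(x)y^2+O(y^4)$, so
$$G=-\frac13\big(Sg+(u\circ g)(g')^2-u\big)(x)\,y^2+O(y^4).$$
For small $r_0$ and $\varepsilon$ we conclude that, in $A_{r_0}$, we have $G\geq cy^2$ when $x\notin Y$ and $G\geq-Cy^2$ always.

The set $Y$ is a compact subset of the attracting basins. So from the first time that $\operatorname{Re}\zeta_k\in Y$, the heights $|y_k|$ decay at a uniform exponential rate, and the sum of their squares is $O(r_0^2)$. Summing $G$ along the orbit gives $\sum_{k<n}L_g(\zeta_k)\geq c\sum_{k<n}y_k^2-O(r_0^2)$. This implies \eqref{hyperbolic derivative} when $r_0$ is small.
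\end{proof}

From now on $g$ denotes a map as in Lemma \ref{expansion}, and $\rho_0={\rm e}^{-16}r_0$. Constants may depend on $f$, on $r$ and on a parameter $\rho$, but never on $g$.

\subsection{Counting returns}
Fix $0<\rho\leq\rho_0$. Let $\chi(\zeta)$ equal $0$ for $|y|\leq\rho/8$, equal $1$ for $|y|\geq\rho/4$, and be affine in $\log|y|$ in between. Let $\tau(\zeta)\in\{0,1,\dots,\infty\}$ be the first time at which the $g$-orbit of $\zeta$ is outside $A_{3\rho}$. Put
$$N(\zeta)=\sum_{0\leq k<\tau(\zeta)}\chi(g^k(\zeta)).$$
Thus $N=\chi+N\circ g$ on $A_{3\rho}$, and $N=0$ elsewhere.

\begin{lemma}\label{returns}
We have $\int\log(1+N)\,dA\leq C$.
\end{lemma}

\begin{proof}
We show that the set $F=\{N>t\}$ has area $O(1/t)$, by finding holes in it at many scales around each of its points. Lift everything to $\C$, and give both half-planes the metric $|d\zeta|/|y|$.

Fix $\zeta$, and write $\zeta_k=g^k(\zeta)$ and $N_n=\sum_{k<n}\chi(\zeta_k)$. Suppose that $n<\tau(\zeta)$ and $\chi(\zeta_n)>0$. Let $\Delta$ be the hyperbolic disk of radius $7$ around $\zeta_n$. We claim that for each $k\leq n$, the branch $\psi_k$ of $g^{-(n-k)}$ taking $\zeta_n$ to $\zeta_k$ extends to $\Delta$ with values in $\{0<|y|<r_0\}$. We argue by downward induction on $k$, continuing $\psi_k$ along the radii of $\Delta$. As long as the image of a radius stays in $\{0<|y|<r_0\}$, it has hyperbolic length at most $14$ by \eqref{hyperbolic derivative}. Since $3\rho\,{\rm e}^{14}<r_0$, it stays in a compact part of this region, where $g$ has no critical point. The claim follows.

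Along each $\psi_i(\Delta)$ the height is at least ${\rm e}^{-14}|y_i|$. So \eqref{hyperbolic derivative} also gives
$${\rm dist}_{\rm hyp}\big(\psi_k(\omega),\zeta_k\big)\leq14\exp\Big(-c\,{\rm e}^{-28}\sum_{k\leq i<n}y_i^2\Big)\qquad(\omega\in\Delta).$$
The function $\chi$ is Lipschitz in the hyperbolic metric. It vanishes at both of these points unless $|y_k|\geq{\rm e}^{-14}\rho/8$. As $k$ runs backwards through such indices, the bound above decreases geometrically. Hence
\begin{equation}\label{neighbors}
\sum_{k<n}\chi(\psi_k(\omega))\leq N_n+C_1\qquad(\omega\in\Delta).
\end{equation}

Let $\Delta'\subset\Delta$ be the hyperbolic disk of radius $1$ around $\operatorname{Re}\zeta_n+{\rm i}\,{\rm e}^5y_n$. Its points have $|y|>{\rm e}^4\rho/8>3\rho$. So $\tau\leq n$ on $\psi_0(\Delta')$, and \eqref{neighbors} gives $N\leq N_n+C_1$ there. Put $s_n=|y_n|/|(g^n)'(\zeta)|$. By the Koebe distortion theorem, $\psi_0(\Delta')$ contains a Euclidean disk $D_n$ of radius $s_n/C_2$ that lies in the annulus
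$$s_n/C_2\leq|\omega-\zeta|\leq C_2s_n,$$
where $C_2$ is an absolute constant. This disk is within distance $1$ of $\zeta$.

Now let $\zeta\in F$ with $t>2C_1$, and let $M$ be a large constant. For each integer $j$ with $0\leq jM\leq t-C_1$, let $n_j$ be the first $n$ with $N_{n+1}>jM$. Then $n_j<\tau(\zeta)$, $\chi(\zeta_{n_j})>0$ and $jM-1<N_{n_j}\leq jM$. Therefore $D_{n_j}$ is disjoint from $F$. By \eqref{hyperbolic derivative},
$$s_{n_{j+1}}/s_{n_j}\leq2\exp\big(-c(\rho/8)^2(M-1)\big).$$
Choose $M$ so that this is less than $C_2^{-2}$. The disks $D_{n_j}$ are then pairwise disjoint.

Let $Q=[-1,2]\times[-2,2]$ and $F_0=F\cap\{0\leq x<1\}$. For $\zeta\in F_0$, each of these disks contributes at least a fixed positive amount to the Marcinkiewicz integral
$$I(\zeta)=\int_Q\frac{{\rm dist}(\omega,F)}{|\omega-\zeta|^3}\,dA(\omega).$$
So $I\geq t/C$ on $F_0$. On the other hand, $\int_F|\omega-\zeta|^{-3}dA(\zeta)\leq2\pi/{\rm dist}(\omega,F)$, and Fubini's theorem gives $\int_{F_0}I\,dA\leq2\pi\,{\rm area}(Q)$. Thus ${\rm area}(F_0)\leq C/t$.
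\end{proof}

\section{Straightening}\label{straightening section}

\subsection{The linearized equation and its dual}
Let $\mathcal Z$ be the set of continuous functions $\beta:\C/\Z\to\C$ that vanish outside $A_1$ and whose distributional derivative satisfies $|\dbar\beta|\leq1$. We regard them as vector fields. Since $\cot\pi\zeta$ is a fundamental solution of $\dbar$ on $\C/\Z$, they are uniformly bounded and have modulus of continuity $O(t\log\frac1t)$. Thus $\mathcal Z$ is convex and compact in the uniform topology. Call $\beta$ \textit{symmetric} if $\beta(\bar\zeta)=\overline{\beta(\zeta)}$.

Let $E\subset H_r$ be a finite-dimensional subspace. Given $w\in H_r$, we want to solve
\begin{equation}\label{linear}
w=v-(\beta\circ g-g'\beta)\quad\text{on }\T,
\end{equation}
with $v\in E$ and with $\beta$ a symmetric multiple of an element of $\mathcal Z$. We do this by duality. For a finite real signed measure $m$ on $\T$, write $m(w)=\int w\,dm$ and put
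\begin{align*}
\|m\|_\rho&=\sup\{|m(w)|: w\text{ holomorphic on }A_\rho,\ |w|\leq1\},\\
\|m\|_E&=\sup\{|m(v)|: v\in E,\ |v|_r\leq1\},\\
\Lambda_g(m)&=\sup\{|m(\beta\circ g-g'\beta)|:\beta\in\mathcal Z\}.
\end{align*}
The norm $\|m\|_\rho$ increases as $\rho$ decreases. Constants never depend on $m$.

\begin{definition}
The space $E$ is \textit{transversal} at $f$ if there is a constant $C_0$ such that
\begin{equation}\label{dual}
\|m\|_r\leq C_0\big(\Lambda_g(m)+\|m\|_E\big)
\end{equation}
for all $m$ and all $g$ in a neighborhood of $f$ in $f+H_r$.
\end{definition}

The Cauchy transform of a measure $\sigma$ on $\T$ is $\mathcal C\sigma(\zeta)=\int\cot\pi(t-\zeta)\,d\sigma(t)$. It is locally integrable, and it is holomorphic off $\T$. For every continuous, compactly supported $\eta$ with $\dbar\eta$ bounded,
\begin{equation}\label{cauchy}
\sigma(\eta)=\int\mathcal C\sigma\;\dbar\eta\,dA.
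\end{equation}

We say that $E$ \textit{interpolates} if its elements take arbitrary real values at the critical points of $f$ on $\T$. The same then holds for all $g$ near $f$, with uniform bounds. If $f$ has $k$ critical points on $\T$, then $\mathcal P_k$ interpolates. We decrease $\varepsilon$ so that this holds uniformly for all our maps $g$.

\begin{lemma}\label{comparison}
Let $\rho\leq2\rho_0$ and $q=\mathcal C(g'm)$.
\begin{enumerate}
\item[(a)] We have $|q|\leq C\|m\|_\rho$ on $\{|y|\geq3\rho/2\}$.
\item[(b)] If $E$ interpolates and $g$ is near $f$, then $\|m\|_\rho\leq C\big(\max_{|y|=\rho/2}|q|+\|m\|_E\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because $t\mapsto g'(t)\cot\pi(t-\zeta)$ is bounded and holomorphic on $A_\rho$.

For (b), let $w$ be holomorphic on $A_\rho$ with $|w|\leq1$. Choose $v\in E\otimes\C$ of bounded norm that agrees with $w$ at the critical points of $g$ on $\T$. Then $w_1=(w-v)/g'$ is holomorphic on $A_\rho$ and bounded on $|y|=\rho/2$, and $m(w)=m(v)+(g'm)(w_1)$. By Cauchy's formula, $|(g'm)(w_1)|\leq\max_{|y|=\rho/2}|qw_1|$.
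\end{proof}

\subsection{A gain of analyticity}

\begin{proposition}\label{gain}
For every $0<\rho\leq\rho_0$ there is a constant $C$ such that, for all $g$ and $m$,
$$\|m\|_\rho\leq C\big(\Lambda_g(m)+\|m\|_{2\rho}\big).$$
\end{proposition}

\begin{proof}
Put $B=\Lambda_g(m)+\|m\|_{2\rho}$ and $q=\mathcal C(g'm)$. Then $\|m\|_{\mathcal P_k}\leq B$, and $|q|\leq CB$ outside $A_{3\rho}$ by Lemma \ref{comparison}(a). Let $0\leq\theta\leq1$ be a smooth function that equals $1$ on $A_{3\rho}$ and is supported in $A_{4\rho}$.

\textit{Step 1: $q$ is almost invariant.} Let $\mu$ be a Borel function with $|\mu|\leq1$ that vanishes outside $A_{3\rho}$. Multiply $\int\cot\pi(\zeta-\omega)\mu(\omega)\,dA(\omega)$ by a fixed cutoff function. This gives $\beta\in C\mathcal Z$ with $\dbar\beta=\mu$ on $A_{1/2}$. Choose $v\in\mathcal P_k\otimes\C$ of bounded norm with $v(a)=\beta(g(a))$ at every critical point $a\in\T$ of $g$, and put
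$$\eta=\theta\,\frac{\beta\circ g-v}{g'}.$$
Since $\beta\circ g-\beta(g(a))=O\big(|\zeta-a|^2\log\frac1{|\zeta-a|}\big)$, the function $\eta$ extends continuously to the critical points. Away from them,
$$\dbar\eta=\theta\,g^*\mu+\frac{\beta\circ g-v}{g'}\,\dbar\theta.$$
This holds globally as an identity of distributions, because $\eta$ is bounded. Apply \eqref{cauchy} to $\sigma=g'm$ and $\eta-\beta$. The terms supported outside $A_{3\rho}$ are $O(B)$, so
$$m(\beta\circ g-g'\beta)-m(v)=\int_{A_{3\rho}}q\,(g^*\mu-\mu)\,dA+O(B).$$
The left side is also $O(B)$. Hence
\begin{equation}\label{almost invariant}
\Big|\int_{A_{3\rho}}q\,(g^*\mu-\mu)\,dA\Big|\leq CB.
\end{equation}

\textit{Step 2: a weighted bound.} Let $p(t)=t/(1+t)$, with $p(\infty)=1$. Take $\mu=p(N)\,\bar q/|q|$, with $\mu=0$ where $q=0$. Then $q\mu=p(N)|q|$ and $|g^*\mu|\leq p(N\circ g)$. So \eqref{almost invariant} gives
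$$\int_{A_{3\rho}}\big(p(N)-p(N\circ g)\big)|q|\,dA\leq CB.$$
The integrand is non-negative. Where $\rho/4\leq|y|<3\rho$ we have $N=1+N\circ g$, and so $p(N)-p(N\circ g)\geq(1+N)^{-2}$. Therefore
$$\int_{\rho/4\leq|y|<3\rho}\frac{|q|}{(1+N)^2}\,dA\leq CB.$$

\textit{Step 3: removing the weight.} Let $D$ be a disk of radius $\rho/4$ whose center $\zeta$ satisfies $|y|=\rho/2$. The function $\log|q|$ is subharmonic on $D$. By Jensen's inequality and Lemma \ref{returns},
$$\log|q(\zeta)|\leq\log\Big(\frac1{|D|}\int_D\frac{|q|\,dA}{(1+N)^2}\Big)+\frac2{|D|}\int_D\log(1+N)\,dA\leq\log(CB),$$
where $|D|$ is the area of $D$. Lemma \ref{comparison}(b) with $E=\mathcal P_k$ finishes the proof.
\end{proof}

\begin{corollary}\label{trigonometric}
The space $\mathcal P_n$ is transversal at $f$ for all large $n$.
\end{corollary}

\begin{proof}
Truncating Fourier series gives
$$\|m\|_{2\rho_0}\leq C_n\|m\|_{\mathcal P_n}+C{\rm e}^{-2\pi n\rho_0}\|m\|_{\rho_0}.$$
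Insert this in Proposition \ref{gain}. For large $n$ the last term is absorbed by the left side. Finally, $\|m\|_r\leq\|m\|_{\rho_0}$.
\end{proof}

\subsection{Transversality of the space of rational maps}\label{transversal subsection}

\begin{proposition}\label{transversal}
Let $f\in\Rat_d(\R)$, $d\geq 2$, be admissible and not a flexible Latt\`es map. Then $E=T_f\Rat_d(\R)\subset H_r$ is transversal at $f$.
\end{proposition}

\begin{proof}
The space $E\otimes\C$ consists of all holomorphic sections of the line bundle $f^*T\hat\C$, which has degree $2d$. So its elements can be prescribed freely on any effective divisor of degree $2d-2$. In particular, $E$ interpolates. The space $E\otimes\C$ also contains $f'\xi$ for the holomorphic vector fields $\xi=1,{\rm e}^{\pm2\pi{\rm i}\zeta}$.

Suppose the proposition fails. Since $\|m\|_r\leq\|m\|_{\rho_0}$, there are maps $g_n\to f$ in $f+H_r$ and measures $m_n$ with
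$$\|m_n\|_{\rho_0}=1,\qquad\Lambda_{g_n}(m_n)+\|m_n\|_E\to0.$$
We will show that $f$ is a flexible Latt\`es map.

\textit{Step 1: a non-zero limit.} Repeated use of Proposition \ref{gain} shows that $\|m_n\|_\rho$ is bounded for each $\rho>0$. By Lemma \ref{comparison}(a), the functions $\mathcal C(g_n'm_n)$ are locally bounded off $\T$.

For the three fields $\xi$ above, $m_n(g_n'\xi)=m_n(f'\xi)+o(1)\to0$. So there are real measures $e_n\to0$, supported on three fixed non-critical points of $\T$, such that $\sigma_n=g_n'm_n-e_n$ annihilates these fields. Then $\mathcal C\sigma_n=O({\rm e}^{-4\pi|y|})$ as $|y|\to\infty$. Hence $q_n=\mathcal C\sigma_n\,d\zeta^2$ is an integrable quadratic differential on $\hat\C$ that is holomorphic on $\Omega=\hat\C-\T$. By \eqref{cauchy} and a partition of unity,
\begin{equation}\label{global cauchy}
\sigma_n(\eta)=\int_{\hat\C}q_n\,\dbar\eta
\end{equation}
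for every continuous vector field $\eta$ on $\hat\C$ with $\dbar\eta$ bounded.

Along a subsequence, $q_n\to q$ locally uniformly on $\Omega$. Lemma \ref{comparison}(b) shows that $q\not\equiv0$. By symmetry, $q$ vanishes identically on neither hemisphere.

\textit{Step 2: almost invariance on the sphere.} Let $\theta$ be the cutoff function from the proof of Proposition \ref{gain}, with $\rho=\rho_0$. We claim that
\begin{equation}\label{global}
\int_{\hat\C}q_n\big(\theta\,g_n^*\mu+(1-\theta)f^*\mu-\mu\big)\to0
\end{equation}
uniformly over all Beltrami differentials $\mu$ on $\hat\C$ with $|\mu|\leq1$.

Let $\beta$ be the continuous vector field on $\hat\C$ with $\dbar\beta=\mu$ that vanishes at three fixed points. These fields are uniformly bounded and have modulus of continuity $O(t\log\frac1t)$. Near $\T$ they agree with elements of $C\mathcal Z$. Choose $v\in E\otimes\C$ such that
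\begin{itemize}
\item $v(a)=\beta(g_n(a))$ at each critical point $a\in\T$ of $g_n$;
\item $v=\beta(f(a))+O((z-a)^\ell)$, in fixed local coordinates, at each critical point $a\notin\T$ of $f$ of multiplicity $\ell$.
\end{itemize}
These conditions prescribe $v$ on a divisor of degree $2d-2$. The points of this divisor converge without colliding as $n\to\infty$, so $v$ can be chosen uniformly bounded. As before, the vector field
$$\eta=\theta\,\frac{\beta\circ g_n-v}{g_n'}+(1-\theta)\,\frac{\beta\circ f-v}{f'}$$
is continuous on $\hat\C$. Its $\dbar$-derivative is $\theta\,g_n^*\mu+(1-\theta)f^*\mu$ plus $\dbar\theta$ times the difference of the two quotients. On the support of $\dbar\theta$ this difference tends to $0$ uniformly, and $q_n$ is bounded there. By \eqref{global cauchy}, the integral in \eqref{global} equals
$$m_n(\beta\circ g_n-g_n'\beta)-m_n(v)-e_n(\eta-\beta)+o(1).$$
Each term tends to $0$, which proves the claim.

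\textit{Step 3: an invariant line field.} Put $\mu_n=\bar q_n/|q_n|$ and $\mu_\infty=\bar q/|q|$. Take $\mu=\mu_n$ in \eqref{global} and pass to real parts:
$$\int_{\hat\C}|q_n|\Big(1-\operatorname{Re}\big[\bar\mu_n\big(\theta\,g_n^*\mu_n+(1-\theta)f^*\mu_n\big)\big]\Big)\to0.$$
The integrands are non-negative. They converge almost everywhere to $|q|\big(1-\operatorname{Re}[\bar\mu_\infty f^*\mu_\infty]\big)$. By Fatou's lemma, $f^*\mu_\infty=\mu_\infty$ almost everywhere.

\textit{Step 4: the Fatou set is empty.} Otherwise, by Sullivan's theorem and the classification of periodic Fatou components, $f$ has an attracting cycle, a parabolic cycle or a cycle of rotation domains. Accordingly, let $D$ be a small trapping neighborhood of the cycle, a union of small attracting petals, or a cycle of thin invariant annuli. In each case $D$ is open, $f(D)\subseteq D$, and $\overline D$ meets the Julia set in a finite set. So $\overline D$ is not backward-invariant. As $f$ is open, there is a closed disk $D'\subset f^{-1}(D)-\overline D$, which we may take inside $\Omega$. We show that $\int_{D'}|q|=0$, contradicting Step 1.

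In the attracting case $f(\overline D\cup D')\subset D$. For large $n$, the map $g_n$ also sends $(D\cup D')\cap\operatorname{supp}\theta$ into $D$. Apply \eqref{global} to the differential that equals $\mu_n$ outside $D$ and $0$ on $D$. This gives
$$\int_{\hat\C-D}|q_n|\leq\int_{\hat\C-(D\cup D')}|q_n|+o(1).$$
Hence $\int_{D'}|q_n|\to0$.

In the other two cases we may assume $\overline D\subset\Omega$. Indeed, $\T$ contains no parabolic cycle, by admissibility. An invariant curve of a rotation domain that met $\T$ would be the closure of an orbit in $\T$ under an iterate of $f$. It would then equal $\T$, which is impossible because $\T$ contains a periodic point.

For continuous $\mu$ with compact support in $\Omega$, the integrands in \eqref{global} are supported in a fixed compact subset of $\Omega$. So $\int q\,(f^*\mu-\mu)=0$. By bounded convergence, this extends to bounded measurable $\mu$ with compact support in $\Omega$. Take $\mu=\mathbf 1_D\,\mu_\infty$. By Step 3, $f^*\mu=\mathbf 1_{f^{-1}(D)}\,\mu_\infty$, and so $\int_{f^{-1}(D)-D}|q|=0$.

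\textit{Conclusion.} The invariant line field $\mu_\infty$ is holomorphic on a non-empty open subset of the Julia set; that is, it is given there by a holomorphic quadratic differential. By \cite[Lemma 3.16]{McM}, a rational map with such a line field is double covered by an integral torus endomorphism. So $f$ is a flexible Latt\`es map, a contradiction.
\end{proof}

\subsection{Integration}

\begin{proposition}\label{integration}
Let $E$ be transversal at $f$. Let $F$ be a $C^2$ map from a neighborhood of $0$ in $E$ to $H_r$ such that $F(0)=0$ and $DF(0)$ is the inclusion. If $w\in H_r$ and $\delta=|w|_r$ is small enough, then there are $\lambda\in E$ with $|\lambda|_r\leq2C_0\delta$ and an ${\rm e}^{4C_0\delta}$-quasi-conformal homeomorphism $\Phi$ of $\hat\C$ preserving $\T$ such that
$$\Phi\circ(f+w)=(f+F(\lambda))\circ\Phi\quad\text{on }\T.$$
\end{proposition}

\begin{proof}
For $g$ near $f$ and small $\lambda$, consider the real functions on $\T$ of the form
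$$DF(\lambda)v-(\beta\circ g-g'\beta),\qquad v\in E,\ |v|_r\leq1,\quad\beta\in\mathcal Z\text{ symmetric}.$$
They form a compact convex set. The set $\mathcal Z$ is invariant under multiplication by unimodular constants and under symmetrization. So the supremum of a measure $m$ over this set is $\Lambda_g(m)+\sup_{|v|_r\leq1}m(DF(\lambda)v)$. For small $\lambda$, this is at least
$$\Lambda_g(m)+\|m\|_E-\frac{\|m\|_r}{2C_0}\geq\frac{\|m\|_r}{2C_0}$$
by \eqref{dual}. By the Hahn--Banach theorem, there are $v\in E$ with $|v|_r\leq2C_0\delta$ and a symmetric $\beta\in2C_0\delta\,\mathcal Z$ such that
\begin{equation}\label{solved}
DF(\lambda)v-w=\beta\circ g-g'\beta\quad\text{on }\T.
\end{equation}

We integrate this equation by Euler's method. Fix a large $n$ and put $\lambda_0=0$. Given $\lambda_j$, let
$$g_j=f+F(\lambda_j)+(1-j/n)w.$$
For $j<n$, let $(v_j,\beta_j)$ solve \eqref{solved} for $(g_j,\lambda_j)$, and put $\lambda_{j+1}=\lambda_j+v_j/n$. Since $|\lambda_j|_r\leq2C_0\delta$, all steps are defined when $\delta$ is small, independently of $n$. On $\T$,
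$$g_{j+1}=g_j+\frac1n(\beta_j\circ g_j-g_j'\beta_j)+O(n^{-2}),\qquad g_{j+1}'=g_j'+O(n^{-1}).$$
Let $\phi_j$ be the time-$\frac1n$ map of the flow of $\beta_j$. It preserves $\T$, and $\phi_j={\rm id}+\frac1n\beta_j+O(n^{-2}\log n)$ by the modulus of continuity of $\beta_j$. Therefore
\begin{equation}\label{error}
\phi_j\circ g_j-g_{j+1}\circ\phi_j=O(n^{-2}\log n)\quad\text{on }\T.
\end{equation}

The time-$t$ map of a vector field with $|\dbar\beta|\leq b$ is ${\rm e}^{2bt}$-quasi-conformal \cite{Rei}. So the maps $\Phi_j=\phi_{n-1}\circ\dots\circ\phi_j$, with $\Phi_n={\rm id}$, are $K$-quasi-conformal for $K={\rm e}^{4C_0\delta}$. They are the identity outside $A_1$. For small $\delta$ we have $K\leq\frac32$, and they are then uniformly H\"older with exponent $\frac23$.

Consider the maps $\Phi_j\circ g_j\circ\phi_{j-1}\circ\dots\circ\phi_0$ on $\T$. The first is $\Phi_0\circ(f+w)$ and the last is $(f+F(\lambda_n))\circ\Phi_0$. By \eqref{error}, consecutive ones differ by $O\big((n^{-2}\log n)^{2/3}\big)$. The sum of these $n$ errors tends to $0$. Letting $n\to\infty$ along a subsequence on which $\Phi_0$ and $\lambda_n$ converge, we obtain $\Phi$ and $\lambda$.
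\end{proof}

\begin{proof}[Proof of Theorem \ref{straightening}]
Choose $r$ so small that $\overline{A_r}\subset U$ and $f(\overline{A_r})\subset\C/\Z$. For small $\delta$ we have $g=f+w$ with $w\in H_r$ and $|w|_r\leq C\delta$. The map $f$ is tame by Proposition \ref{tame}, and $T_f\Rat_d(\R)$ is transversal by Proposition \ref{transversal}. Apply Proposition \ref{integration} to a chart of $\Rat_d(\R)$ centered at $f$.
\end{proof}

\begin{example}
The existence of a periodic point cannot be dropped from Theorem \ref{straightening}. Suppose that $\hat\R$ lies in a Herman ring of $f$. Near the circle, $f$ is analytically conjugate to an irrational rotation. Replacing the angle by nearby rational angles gives arbitrarily small perturbations of finite order. None of them is conjugate to the restriction of a rational map of degree at least $2$.
\end{example}

\section{Density of hyperbolicity and the real entropy}\label{density section}

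\subsection{Admissible maps are dense}

\begin{lemma}\label{generic}
The admissible maps that are not flexible Latt\`es maps are dense in $\Rat_d(\R)$.
\end{lemma}

\begin{proof}
Each of the following conditions confines a map to a proper algebraic subset of $\Rat_d(\C)$: having a multiple critical point, being a flexible Latt\`es map, and having a cycle of a given period with multiplier $\pm1$. So the real maps satisfying none of them form a residual subset of $\Rat_d(\R)$. It remains to show that every non-empty open set $\mathcal W\subset\Rat_d(\R)$ has a non-empty open subset whose members all have a periodic point on $\T$.

Suppose some $f\in\mathcal W$ has no periodic point on $\T$. Then $f|_\T$ has degree one and is monotonically semi-conjugate to an irrational rotation \cite{AK}. Analytic circle maps have no wandering intervals \cite{MMS}, so $f|_\T$ is a homeomorphism. The maps $f_t=f+t$ are compositions of $f$ with rotations, so they lie in $\mathcal W$ for $0\leq t\leq t_0$ if $t_0>0$ is small. Lift them to $\R$.

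The rotation number is strictly increasing in $t$ at irrational values. Pick a fraction $a/b$ strictly between the rotation numbers of $f_0$ and $f_{t_0}$. The periodic function $f_t^b(x)-x-a$ is negative for $t=0$ and positive for $t=t_0$. It is never constant, because $d\geq2$. So it takes both signs for some $t$. This persists near $f_t$ and produces a periodic point.
\end{proof}

\subsection{Proof of the density theorem}
Theorem \ref{straightening} concerns perturbations on a fixed annulus, whereas (C) concerns the $C^\omega$ topology. The next lemma bridges the two.

\begin{lemma}\label{neighborhood}
Let $f$ be as in Theorem \ref{straightening}, and let $\mathcal W$ be a neighborhood of $f$ in $\Rat_d(\R)$. The analytic circle maps that are quasi-symmetrically conjugate to a member of $\mathcal W$ form a $C^\omega$ neighborhood of $f$.
\end{lemma}

\begin{proof}
Let $r_j=2^{-j}r$, where $j\geq1$ and $r$ is small. Consider the set of $w\in H_{r_j}$ for which $f+w$ is tame and quasi-symmetrically conjugate to a member of $\mathcal W$. Let $\mathcal O_j$ be its interior in $H_{r_j}$. Theorem \ref{straightening} shows that $0\in\mathcal O_1$.

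We claim that $\mathcal O_j\subset\mathcal O_{j+1}$. Let $w\in\mathcal O_j$, and apply Corollary \ref{trigonometric} and Proposition \ref{integration} to the tame map $f+w$ and the radius $r_{j+1}$. They show that every map close to $f+w$ in $f+H_{r_{j+1}}$ is quasi-symmetrically conjugate to $f+w+v$, where $v$ is a small trigonometric polynomial of bounded degree. Then $w+v\in\mathcal O_j$. Since tameness is open, the claim follows.

Now choose closed balls $B_j\subset H_{r_j}$ around $0$, of positive radii, such that $K_j=B_1+\dots+B_j\subset\mathcal O_j$. This can be done inductively: by Montel's theorem $K_j$ is compact in $H_{r_{j+1}}$, and it lies in the open set $\mathcal O_{j+1}$. The convex set $\bigcup_jK_j$ contains a ball of every $H_{r_j}$. So it is a $C^\omega$ neighborhood of $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{density}]
Let $\mathcal W\subset\Rat_d(\R)$ be open and non-empty. By Lemma \ref{generic}, it contains a map $f$ as in Theorem \ref{straightening}. Shrink $\mathcal W$ around $f$ so that the critical points on $\T$ of all its members are simple. By Lemma \ref{neighborhood} and (C), some $R\in\mathcal W$ is quasi-symmetrically conjugate on $\T$ to a hyperbolic analytic map $g$. We verify the criterion in (A) for $R$.

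The map $R$ has a periodic point because $g$ does. Every periodic point of $g$ is the limit of a forward or backward orbit of its return map that never lands on it and converges exponentially fast. The conjugacy is H\"older, so the same holds for $R$. This rules out the multipliers $\pm1$.

Finally, the critical points of $R$ on $\T$ are turning points. They correspond to turning points of $g$, which lie in attracting basins. So they lie in attracting basins of $R$.
\end{proof}

\subsection{The real entropy}

\begin{proof}[Proof of Corollary \ref{entropy}]
By Theorem \ref{density}, the classes of maps that are hyperbolic on $\hat\R$ form an open dense subset of $\mathcal M'_d-\mathcal S'$. On this set ${\rm e}^{h_\R}$ is algebraic, because all turning points are attracted by cycles \cite[Lemma 4.3]{Fil18}. The function $h_\R$ is continuous \cite[Proposition 2.7]{Fil18}, so it is locally constant there.

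If ${\rm e}^t$ is transcendental, the closed set $\{h_\R=t\}$ misses this open dense set. Hence it is nowhere dense. The space $\mathcal M'_{d,s}-\mathcal S'$ is a connected manifold of dimension $2d-2$, on which $h_\R$ has range $[\log\max(|s|,1),\log d]$ \cite[Propositions 2.5 and B.1]{Fil18}. So the isentrope separates it. A subset of an $n$-manifold with empty interior has dimension at most $n-1$, and a subset that separates a connected $n$-manifold has dimension at least $n-1$ \cite[Chapter IV]{HW}.
\end{proof}

\appendix
\section{The Schwarzian inequality}\label{appendix}

\begin{proof}[Proof of Proposition \ref{tame}]
Let $X\subset\T$ be the complement of the attracting basins. It is compact and completely invariant under $f|_\T$, and we may assume that it is non-empty. It suffices to find a continuous function $u$ on $X$ satisfying \eqref{schwarzian}. Indeed, the left side of \eqref{schwarzian} is upper semi-continuous, so $u$ can then be replaced by a trigonometric polynomial that is uniformly close to it on $X$.

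\textit{Step 1.} We claim that
\begin{equation}\label{upper}
S(f^n)(x)\leq C\,(f^n)'(x)^2\qquad(x\in X,\ n\geq0).
\end{equation}
If $f$ has a critical point, then this is a turning point, so $f$ is non-invertible and (B) applies. Let $V$ be the union of the open neighborhoods that (B) assigns to the critical points in $X$. By (A) and compactness, there is $\kappa>1$ such that $|(f^j)'(x)|\geq\kappa^j/C$ whenever $x,\dots,f^{j-1}(x)\in X-V$.

Let $x\in X$ with $(f^n)'(x)\neq0$. Let $\ell\geq0$ be minimal such that $f^k(x)\notin V$ for $\ell\leq k<n$. Then $S(f^\ell)(x)\leq0$. Since $Sf$ is bounded above, the chain rule gives
$$S(f^n)(x)\leq\sum_{k=\ell}^{n-1}Sf(f^k(x))\,(f^k)'(x)^2\leq C\sum_{k=\ell}^{n-1}\kappa^{-2(n-k)}(f^n)'(x)^2.$$
This proves \eqref{upper}.

For $x\in X$, put
$$b(x)=\sup\Big\{\frac{S(f^n)(t)}{(f^n)'(t)^2}:\ n\geq0,\ t\in\T,\ f^n(t)=x,\ (f^n)'(t)\neq0\Big\}.$$
This function is lower semi-continuous, and $0\leq b\leq C$ by \eqref{upper}. By the chain rule, at every non-critical point of $X$,
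\begin{equation}\label{subaction}
Sf\leq(b\circ f)(f')^2-b.
\end{equation}

\textit{Step 2.} Suppose that no continuous $u$ exists. Put $S_M=\max(Sf,-M)$, which is continuous. The affine space of functions $S_M+(u\circ f)(f')^2-u$, with $u\in C(X)$, misses the open cone of negative functions. By the Hahn--Banach theorem, there is a probability measure $\nu_M$ on $X$ with $f_*((f')^2\nu_M)=\nu_M$ and $\int S_M\,d\nu_M\geq0$. A weak limit $\nu$ of these measures as $M\to\infty$ satisfies
\begin{equation}\label{twisted}
f_*\big((f')^2\nu\big)=\nu,\qquad\int Sf\,d\nu\geq0.
\end{equation}
In particular, $\nu$ gives no mass to the critical points.

By \eqref{twisted}, the right side of \eqref{subaction} has integral $0$. So equality holds in \eqref{subaction} $\nu$-almost everywhere, and $Sf$ is $\nu$-essentially bounded. Since $Sf\to-\infty$ at the critical points, the support of $\nu$ contains none of them. The support is then forward-invariant by \eqref{twisted}, and $f$ is uniformly expanding on it by (A). But iterating \eqref{twisted} gives $\int((f^n)')^2\,d\nu=1$ for all $n$, a contradiction.
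\end{proof}

\end{document}
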